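\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\dur}{\mathrm{dur}}

\title{Clocked ultrametrics for metrical task systems\\ on trees and the line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the randomized competitive ratio of metrical task systems (MTS) on $n$-point tree metrics. It is $\Theta((\log n)^{3/2})$ in the worst case, and the worst case is attained by $n$ equally spaced points on the line. The previous bounds were $\Omega(\log n)$ and $O((\log n)^2)$, even for the line. Our algorithm is $(1+\e)$-competitive for service costs and $O((\log n)^{3/2}\sqrt{\log(1/\e)})$-competitive for movement costs, and it also works in normed spaces of fixed dimension. It runs the HST algorithm of Coester and Lee on a hierarchy of partitions that slide as cost accumulates.

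The lower bound also shows that the randomized $k$-server problem has competitive ratio $\Omega((\log k)^{3/2})$ on the real line.
\end{abstract}

\section{Introduction}

Fix a metric space $(X,d_X)$ with $n>1$ points. In a metrical task system \cite{BLS92}, an algorithm starts at a point $x_0\in X$ and receives, one at a time, cost functions $\bc=\langle c_1,\dots,c_T\rangle$ with $c_t:X\to\R_+$. Having seen $c_t$, it selects a point $x_t$ and pays the \emph{service cost} $c_t(x_t)$ and the \emph{movement cost} $d_X(x_{t-1},x_t)$. Write $\cost^*(\bc)$ for the least total cost achievable when $\bc$ is known in advance. A randomized online algorithm is \emph{$\alpha$-competitive} if its expected total cost is at most $\alpha\cdot\cost^*(\bc)+\beta$ for all $x_0$ and $\bc$. Throughout, $\beta$ denotes a quantity that does not depend on $\bc$.

The optimal ratio is $O((\log n)^2)$ on every $n$-point space \cite{BCLL19}; see \cite{BBBT97,FM03} for earlier bounds. Bubeck, Coester and Rabani \cite{BCR23} proved that it is $\Omega(\log n)$ on every space, and $\Omega((\log n)^2)$ on certain series-parallel graphs.

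\paragraph{Trees and the line.}
A \emph{tree metric} is the path metric of an edge-weighted tree, restricted to a subset of the vertices. Ultrametrics, also called \emph{HST metrics}, are a special case, and there the ratio is $\Theta(\log n)$ \cite{BCLL19,BCR23}. For a tree of combinatorial depth $D$, the ratio is $O(D\log n)$ \cite{BCLL19}. For deep trees, the available method is a random embedding into HSTs \cite{Bar96,FRT04}, which loses a factor $\Theta(\log n)$ already for a path. To our knowledge, no bounds better than $\Omega(\log n)$ and $O((\log n)^2)$ were known for general trees, or for $\{1,\dots,n\}\subseteq\R$. We show that neither bound is tight.

\subsection{Refined guarantees}

Following \cite{BBN10}, call an algorithm \emph{$\alpha$-competitive for service costs} if its expected service cost is at most $\alpha\cdot\cost^*(\bc)+\beta$, and likewise for movement costs. Our starting point is the main theorem of Coester and Lee, together with its corollary.

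\begin{theorem}[\cite{CL19}]\label{thm:CL}
Every $n$-point ultrametric admits a randomized online algorithm with ratio $1$ for service costs and $O(\log n)$ for movement costs. Every $n$-point metric space admits one with ratios $1$ and $O((\log n)^2)$.
\end{theorem}

We pass from ultrametrics to all trees at the price of a factor $\sqrt{\log n}$, and we prove that this price must be paid.

\begin{theorem}\label{thm:upper}
Let $X$ be an $n$-point tree metric and let $0<\e\le 1/2$. There is a randomized online algorithm on $X$ that is $(1+\e)$-competitive for service costs and
\[
O\big((\log n)^{3/2}\sqrt{\log(1/\e)}\big)\text{-competitive}
\]
for movement costs. In particular, the competitive ratio is $O((\log n)^{3/2})$. The same holds for $n$-point subsets of a $q$-dimensional normed space, with an implicit constant depending only on $q$.
\end{theorem}

No assumption is made on the depth, the degrees, or the aspect ratio. The lower bound holds even for \emph{set chasing}, where each request is a nonempty set that the algorithm has to enter and only movement is charged.

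\begin{theorem}\label{thm:lower}
On $\{1,\dots,n\}\subseteq\R$, every randomized online algorithm for MTS, or for set chasing, has competitive ratio $\Omega((\log n)^{3/2})$.
\end{theorem}

\begin{remark}[What remains open]
The two theorems match for every fixed $\e$. We do not know whether the movement ratio $O((\log n)^{3/2})$ can be combined with service ratio exactly $1$. Nor do we know whether the bound holds in Euclidean space with a constant independent of the dimension.
\end{remark}

\paragraph{The $k$-server problem.}
The conjecture that the randomized $k$-server ratio is $O(\log k)$ on every space was refuted in \cite{BCR23}, and an $O((\log k)^2)$ bound for all spaces was recently announced \cite{Ope26}. We find that the conjecture fails even on the line.

\begin{corollary}
The randomized competitive ratio of the $k$-server problem is $\Theta((\log k)^{3/2})$ on $k+1$ equally spaced points, and $\Omega((\log k)^{3/2})$ on $\R$.
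\end{corollary}

\begin{proof}
On $k+1$ points, the $k$-server ratio is at least that of set chasing and at most that of MTS, as one sees by tracking the uncovered point \cite[\S2]{BCR23}. An algorithm on $\R$ can be made lazy, and then its servers occupy only initial positions and requested points.
\end{proof}

\subsection{Sliding partitions and the exponent $3/2$}

We describe the ideas informally, for $X=\{1,\dots,n\}$.

\subsubsection{The algorithm}
An HST embedding amounts to a grid at each of $\log n$ scales. A trajectory pays for crossing cells at every scale, so its length is multiplied by $\log n$. Suppose instead that each grid slides, with a velocity that differs by $\pm\delta$ from that of the next coarser grid. The trajectory chooses the signs and may revise them as it goes. With the right signs, crossings can be charged to the decrease, from one scale to the next, of its kinetic energy relative to the grid. The total cost per unit time becomes $O(1/\delta+\delta\log n)$, which is $O(\sqrt{\log n})$ for the best $\delta$.

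MTS has no notion of time in which grids could slide. We therefore give each state of the HST its own clock, namely the value of a work function at that state. Work functions are Lipschitz, so nearby states have nearly synchronized clocks.

Lifting the offline trajectory to a larger ultrametric that maps onto $X$ is an idea of Ebrahimnejad and Lee \cite{EL22}, and embeddings that change over time were used for $k$-server in \cite{BCLLM18}. For general trees we also use heavy paths \cite{ST83}, and a reduction to $O(\log n)$ relevant scales per point in the spirit of \cite{BBMN15}.

\subsubsection{The adversary}
The lower bound adapts the recursion of \cite{BCR23}. Two copies of a hard instance are pulled apart and made to race, and the leader is killed. This raises the online cost per unit of progress from $C$ to $C+\Omega(\sqrt C)$, so $\log n$ levels give $C\approx(\log n)^2$. On the line we pull the copies apart by adding $\pm1$ to their velocities. The contributions of different levels are orthogonal, so the offline speed is only about $\sqrt{\log n}$.

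The same balance produces the factor $(\log n)^{3/4}$ in the matching theorems of \cite{Sho86,LS89,Tal94}. In place of the random walk of \cite{BCR23}, we run the race with a potential of the kind used for unfair two-point systems \cite{BKRS00,BBBT97,Sei99}.

\section{The MTS algorithm}

We begin with a reduction that applies to any finite metric space $(X,d)$. A \emph{clocked ultrametric over $X$ with stretch $L\ge1$} consists of a finite ultrametric space $(Z,d_Z)$, a map $\pi:Z\to X$, and closed sets $O_z\subseteq\R_+$ for $z\in Z$, such that
\begin{equation}\label{eq:stretch}
d(\pi z,\pi z')\le L\big(d_Z(z,z')+|s-s'|\big)\qquad\text{whenever } s\in O_z,\ s'\in O_{z'}.
\end{equation}
We say that $z$ is \emph{open} at the times in $O_z$. A \emph{timetable} for $\bc$ is a sequence $(z_t,s_t)_{t=1}^T$ with $s_t\in O_{z_t}$ and
\begin{equation}\label{eq:timetable}
s_t\ge s_{t-1}+d_Z(z_{t-1},z_t)+c_t(\pi z_t),
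\end{equation}
where $s_0:=0$ and $z_0:=z_1$. Let $\dur(\bc)$ be the infimum of $s_T$ over all timetables for $\bc$.

\begin{lemma}\label{lem:reduction}
Suppose that every cost sequence has a timetable. Then there is a randomized online algorithm on $X$ with expected service cost at most $\dur(\bc)+\beta$ and expected movement cost at most $O(L\log|Z|)\,\dur(\bc)+\beta$.
\end{lemma}

\begin{proof}
Set $W_0:=0$ and, with $\min\emptyset=\infty$,
\[
V_t(z):=\min\{s\in O_z: s\ge W_{t-1}(z)+c_t(\pi z)\},\qquad
W_t(z):=\min_{z'}\big(V_t(z')+d_Z(z',z)\big).
\]
For any timetable, induction and \eqref{eq:timetable} give $W_t(z_t)\le V_t(z_t)\le s_t$. Thus each $W_t$ is finite and $1$-Lipschitz, and $\min W_T\le\dur(\bc)$. Call $z$ \emph{tight at $t$} if $W_t(z)=V_t(z)$, and define costs on $Z$ by
\[
\tilde c_t(z):=\begin{cases}W_t(z)-W_{t-1}(z)&\text{if $z$ is tight at $t$,}\\ c_t(\pi z)+\diam(X)&\text{otherwise.}\end{cases}
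\]
These are determined by $c_1,\dots,c_t$, and $\tilde c_t(z)\ge c_t(\pi z)$. Run the ultrametric algorithm of Theorem~\ref{thm:CL} on them. When it is at $\zeta_t\in Z$, go to $\pi\zeta_t$.

Any minimizer $z'$ in the definition of $W_t(z)$ is tight, because $W_t$ is $1$-Lipschitz. Following minimizers backwards from a minimum of $W_T$ gives a sequence of tight states whose cost in $Z$ telescopes to $\min W_T$, apart from the first move. Hence $(\zeta_t)$ has expected service cost at most $\dur(\bc)+\beta$ and expected movement cost at most $O(\log|Z|)\dur(\bc)+\beta$. This proves the first claim.

If $\zeta_{t-1}$ and $\zeta_t$ are tight at $t-1$ and $t$ respectively, then they are open at $W_{t-1}(\zeta_{t-1})$ and $W_t(\zeta_t)$. These two times differ by at most $\tilde c_t(\zeta_t)+d_Z(\zeta_{t-1},\zeta_t)$, so
\[
d(\pi\zeta_{t-1},\pi\zeta_t)\le L\big(2d_Z(\zeta_{t-1},\zeta_t)+\tilde c_t(\zeta_t)\big).
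\]
Every other move after the first has length at most $\diam(X)\le\tilde c_{t-1}(\zeta_{t-1})+\tilde c_t(\zeta_t)$. Summing over $t$ proves the second claim.
\end{proof}

\subsection{Charts}

From now on, $X$ lies in a space $(Y,d)$ of one of two kinds, equipped with a $1$-Lipschitz map $h:Y\to\R^q$. We write $\|\cdot\|$ for the $\ell_\infty$ norm, $B(y,r)$ for closed balls in $Y$, and $\omega_j:=8^j$ for $j\in\Z$.
\begin{itemize}
\item In the \emph{normed case}, $Y=(\R^q,\|\cdot\|)$ and $h$ is the identity.
\item In the \emph{tree case}, $Y$ is the tree spanned by $X$, with edges viewed as intervals, together with an infinite ray attached above an arbitrary root. Here $q=1$ and $h(y)$ is the signed depth of $y$ below the root.
\end{itemize}

\paragraph{Strips.}
Partition the tree into \emph{heavy paths}: at each branch point, the path arriving from above continues into a branch with the most leaves. The ancestors of a point $y$ form a ray, which passes from one heavy path to another at most $\log_2n$ times. The places where it does so are the \emph{junctions of $y$}.

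For each heavy path $P$, the set of points that have an ancestor in $P$ at a distance in $(\omega_j,5\omega_j)$ is a \emph{strip} of level $j$. In the normed case the only strip is $Y$, and there are no junctions.

Strips are open. Every ball $B(y,\omega_j)$ lies in a strip of level $j$: take the path $P$ that contains the ancestor of $y$ at distance $3\omega_j$. Two points in a strip of the tree have a common ancestor within $5\omega_j$ of one of them. So in both cases
\begin{equation}\label{eq:strip}
d(y,y')\le\|h(y)-h(y')\|+10\omega_j\qquad\text{for $y,y'$ in a common strip of level $j$.}
\end{equation}

\paragraph{Cores.}
Call $x\in X$ a \emph{$j$-core} if
\[
|X\cap B(x,\omega_{j+i})|\le2^{i/4}\,|X\cap B(x,\omega_j)|\qquad\text{for all } i\ge1.
\]
Let $N_j$ be a maximal set of $j$-cores with pairwise distances greater than $2\omega_j$. The \emph{charts} of level $j$ are open sets of two types:
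\begin{itemize}
\item the \emph{still} charts $\{y:d(y,x)<5\omega_j\}$, for $x\in N_j$;
\item the \emph{moving} charts $\{y\in U:d(y,N_j)>2\omega_j\}$, for $U$ a strip of level $j$.
\end{itemize}
Put $K:=\lceil4\log_2n\rceil$.

\begin{lemma}\label{lem:charts}
The following hold.
\begin{enumerate}
\item[(a)] Every ball $B(y,\omega_j)$ lies in a chart of level $j$.
\item[(b)] For $i<j$, a ball of radius $\omega_j$ contains at most $2^{(j-i+1)/4}$ points of $N_i$.
\item[(c)] Each $x\in X$ is a $j$-core for all but at most $K$ values of $j$. A $j$-core lies in exactly one chart of level $j$, and this chart is still.
\item[(d)] For $x\in X$, there are at most $n2^K$ ways to choose a chart containing $x$ at every level.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Use a still chart if $d(y,N_j)<4\omega_j$, and a moving chart otherwise.

(b) The balls of radius $\omega_i$ around the points in question are disjoint, and they lie within distance $\omega_{j+1}$ of each of these points. Apply the core condition to the point whose ball contains the fewest elements of $X$.

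(c) The function $\mu(j):=\log_2|X\cap B(x,\omega_j)|$ increases from $0$ to $\log_2n$. If $x$ is not a $j$-core, then $i<4(\mu(j+i)-\mu(j))$ for some $i\ge1$; in particular, such levels $j$ are bounded below. Cover them greedily, from below, by disjoint intervals $[j,j+i)$ of this form. The total length is less than $4\log_2n$. Next, a $j$-core is within $2\omega_j$ of $N_j$, so it lies in a still chart and in no moving chart. The still charts of one level are disjoint, by (b) with $j=i+1$.

(d) Let $m_j$ count the junctions of $x$ at a distance in $(\omega_j,5\omega_j)$, so that $\sum_jm_j\le\log_2n$. At a level where $x$ is not a core, there are at most $2+m_j\le2^{1+m_j}$ choices. Now use (c).
\end{proof}

We follow a curve in $Y$ by charts, separately at each level $j$. Start with a chart containing the ball of radius $\omega_j$ around the initial point. Keep it until the first moment at which the curve is outside it. Then \emph{change} to a chart containing the ball of radius $\omega_j$ around the current point, and repeat.

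\begin{lemma}\label{lem:changes}
If a curve of length $M$ makes $n_j$ changes at level $j$, then $\sum_j\omega_jn_j\le O(\log K)\,M$.
\end{lemma}

\begin{proof}
Let $E_j$ be the set of points within $6\omega_j$ of $N_j$ or of one of their own junctions. Choose an integer $2\le m\le O(\log K)$ with
\begin{equation}\label{eq:m}
12\sum_{l\ge m}8^{-l}\big(2^{(l+1)/4}+\log_2n\big)\le\tfrac14,
\end{equation}
and put $\tilde E_j:=E_j\setminus\bigcup_{i\le j-m}E_i$. A point lies in at most $m$ of the sets $\tilde E_j$. It therefore suffices to show that, between choosing a chart of level $j$ and leaving it, the curve spends length at least $\omega_j/4$ in $\tilde E_j$.

Let $y$ be the exit point. Either $d(y,N_j)\le5\omega_j$, or $y$ is on the boundary of a strip. In the second case $y$ has a junction at a distance in $[\omega_j,5\omega_j]$, and all points of $B(y,\omega_j/2)$ share that junction. In both cases $B(y,\omega_j/2)\subseteq E_j$.

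The chart was chosen at distance more than $\omega_j$ from $y$. Consider the final stretch of the curve before the exit, starting when it was last at distance $\omega_j/2$ from $y$. In the normed case let $\Gamma$ be the image of this stretch. In the tree case let $\Gamma$ be the geodesic between its ends, which the stretch covers. Call $r\in[0,\omega_j/2]$ \emph{bad} if some point of $\Gamma$ at distance $r$ from $y$ lies in $E_i$ for some $i\le j-m$.

Fix $i=j-l$ with $l\ge m$. By Lemma~\ref{lem:charts}(b), at most $2^{(l+1)/4}$ points of $N_i$ are within $6\omega_i$ of $\Gamma$. In the tree case, $\Gamma$ consists of at most two vertical segments, and the points of each segment have at most $\log_2n$ junctions in total. So level $i$ accounts for bad radii of measure at most $12\omega_i(2^{(l+1)/4}+\log_2n)$. By \eqref{eq:m}, the radii that are not bad have measure at least $\omega_j/4$. Each of them is attained by a point of the stretch that lies in $\tilde E_j$. Since the distance from $y$ is $1$-Lipschitz, the claim follows.
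\end{proof}

\subsection{The clocked ultrametric}

Fix levels $j_0<j_1$ such that every point of $X$ is a $j_0$-core, $5\omega_{j_0}$ is less than the minimum distance in $X$, and $\omega_{j_1}\ge\diam(X)$. Only the levels $j_0,\dots,j_1$ are used below. A chart of level $j_0$ contains at most one point of $X$. Exactly one chart of level $j_1$ meets $X$, and it is still.

Set $\nu:=1/(40q)$ and $\Lambda:=\operatorname{arcsinh}(1/\e)$. We assume for now that $\e\le\nu$ and $2\Lambda\le K$. Define
\begin{equation}\label{eq:delta}
\delta:=\frac1{\sqrt{2\Lambda K}},\qquad\text{so that}\qquad2\Lambda\delta=\frac1{K\delta}\le1.
\end{equation}
To a \emph{tilt} $g\in\delta\Z^q$ we associate an energy and a velocity,
\[
f(g):=\frac\e\Lambda\sum_{i=1}^q\big(\cosh(\Lambda g_i)-1\big),\qquad
u(g):=\nabla f(g)=\big(\e\sinh(\Lambda g_i)\big)_{i=1}^q.
\]
Note that $\|g\|\le1$ if and only if $\|u(g)\|\le1$.

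A state $z\in Z$ consists of a point $\pi z=x\in X$ and one \emph{label} for each level $j$. The label is a chart of level $j$ that contains $x$. If this chart is moving, the label also includes a \emph{direction} $e_j$, which is one of the $2q$ signed coordinate vectors, and a \emph{phase} $a_j\in\{0,\dots,149\}^q$. Put $e_j:=0$ at the other levels, and let $g_j:=\delta\sum_{i\ge j}e_i$. We admit only those states with $\|g_j\|\le1$ for all $j$.

The state $z$ is open at time $s$ if, at each of its moving levels $j$,
\begin{equation}\label{eq:open}
h(x)-s\,u(g_j)\quad\text{is within $3\omega_j$ of}\quad\omega_j(a_j+150\Z^q).
\end{equation}
In words, $h(x)$ must be close to a grid that slides with velocity $u(g_j)$. For $z\ne z'$, let $d_Z(z,z'):=\delta\omega_j/2$, where $j$ is the highest level at which their labels differ. This is an ultrametric.

\begin{lemma}\label{lem:stretch}
We have $|Z|\le n^{O(q)}$, and \eqref{eq:stretch} holds with $L=272/\delta$.
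\end{lemma}

\begin{proof}
Lemma~\ref{lem:charts} gives $|Z|\le n^2\,2^K(2q\cdot150^q)^K$.

Let $z,z'$ be open at $s,s'$, and write $x=\pi z$ and $x'=\pi z'$. We claim that if their labels agree at all levels $\ge j$ and $|s-s'|\le\omega_j$, then $d(x,x')\le17\omega_j$. We use downward induction on $j$. The claim is clear if the common chart of level $j$ is still, as it is for $j=j_1$. Otherwise, \eqref{eq:open} and $\|u(g_j)\|\le1$ show that $h(x)-h(x')$ is within $7\omega_j$ of $150\omega_j\Z^q$. By induction its norm is at most $17\omega_{j+1}=136\omega_j$. Hence its norm is at most $7\omega_j$, and \eqref{eq:strip} proves the claim.

For $z\ne z'$, take the least $j$ with $\omega_j>\max\{2d_Z(z,z')/\delta,\,|s-s'|\}$. Then $d(x,x')\le17\omega_j$, by the claim if $j\le j_1$ and trivially otherwise. Since $\omega_j$ is at most $8$ times this maximum, \eqref{eq:stretch} follows.
\end{proof}

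\subsection{Algorithm and competitive analysis}

The key lemma says that every offline solution can be turned into a short timetable. Its proof occupies Section~\ref{sec:timetable}.

\begin{lemma}[Timetables]\label{lem:timetable}
There is a constant $C_q$, depending only on $q$, with the following property. If $\bc$ has an offline solution in $(X,d)$ with service cost $S$ and movement cost $M$, then
\[
\dur(\bc)\le\frac{S+C_qM}{1-\e}+3\omega_{j_1}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Replace $\e$ by $\min\{\e/2,\nu\}$. This changes $\log(1/\e)$ by at most a factor depending on $q$, and it now suffices to achieve service ratio $1/(1-\e)$. If $2\Lambda>K$, then $\log n\le O(\log(1/\e))$ and the second part of Theorem~\ref{thm:CL} gives the result. So assume $2\Lambda\le K$.

Choose a metric $d$ on $X$ with $2C_q\,d\le d_X\le C_q'\,d$, where $C_q'$ depends only on $q$. For a tree we take a multiple of $d_X$, and for a normed space we take the $\ell_\infty$ metric in suitable coordinates. Build the clocked ultrametric over $(X,d)$. Applied to an optimal solution for $d_X$, Lemma~\ref{lem:timetable} gives $\dur(\bc)\le\cost^*(\bc)/(1-\e)+\beta$. By Lemma~\ref{lem:stretch},
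\[
L\log|Z|\le O\big(q\sqrt{\Lambda K}\,\log n\big)\le O\big(q\,(\log n)^{3/2}\sqrt{\log(1/\e)}\big).
\]
Lemma~\ref{lem:reduction} completes the proof.
\end{proof}

\subsection{Construction of the timetable}\label{sec:timetable}

Let $x_0,\dots,x_T$ be the offline solution. Join consecutive points by geodesics (straight segments in the normed case), and follow the resulting curve by charts as in Lemma~\ref{lem:changes}. There is no change at level $j_1$.

We parametrize the curve by $\sigma\in[0,\Sigma]$ as follows. It travels at speed $\nu$. Right after each change at level $j$, it pauses for a \emph{toll} of duration $\delta\omega_j/2$. On reaching $x_t$, and after any tolls due there, it pauses for $c_t(x_t)$; let $\sigma_t$ be the end of this pause. A final pause ensures $\Sigma>\sigma_T$. Since $\delta\log K\le O(1)$, Lemma~\ref{lem:changes} gives
\begin{equation}\label{eq:sigmaT}
\sigma_T\le S+O(q)\,M.
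\end{equation}
We regard $h$ and the arclength $\ell$ as functions of $\sigma$.

\paragraph{Clocks.}
Consider a tilt $g$ with $\|u(g)\|\le5\nu$ and a \emph{reserve} $b\in[0,1]$. A \emph{$(g,b)$-clock} on an interval is a function $\tau$ whose increments satisfy
\begin{equation}\label{eq:clock}
\big(1-f(g)-\e b\big)\,\Delta\tau=\Delta\sigma+b\,\Delta\ell-\langle g,\Delta h\rangle.
\end{equation}
Since $\Lambda\ge1$, we have $0\le f(g)\le q\|u(g)\|\le1/8$. So the coefficient on the left lies in $[3/4,1]$. Also $|\langle g,\Delta h\rangle|\le q\nu\,\Delta\sigma$. Hence
\begin{equation}\label{eq:rate}
\Delta\tau\ge\Delta\sigma/2\quad\text{always,}\qquad\Delta\tau\ge\Delta\sigma\quad\text{during pauses.}
\end{equation}

\paragraph{Pieces.}
From the top level down, we build nested partitions of $[0,\Sigma)$ into half-open intervals, called \emph{pieces}. Each piece has a tilt, a reserve and a clock. Level $j_1$ has one piece, with $g=0$, $b=1$ and $\tau(0)=0$.

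Take a piece of level $j+1$ with data $(g,b,\tau)$, write $u=u(g)$, and cut the piece at the changes of level $j$. Each resulting interval has a single chart of level $j$. If that chart is still, or if $b=0$, the interval becomes a piece of level $j$ and inherits $(g,b,\tau)$.

Otherwise we divide the interval, from left to right, into \emph{moving pieces}. Let $\Delta$ denote increments since the left endpoint of the current piece, and put
\[
R:=\Delta h-u\,\Delta\tau,\qquad\Theta:=\|R\|+\frac{\e\,\Delta\tau+\Delta\ell}{K\delta}.
\]
The piece ends when $\Theta$ first reaches $\omega_j$, in which case it is \emph{complete}, or else when the interval ends. There are finitely many pieces, since $\Theta\le O(\Delta\sigma)$. The \emph{direction} of the piece is a signed coordinate vector $e$ such that $\langle e,R\rangle=\|R\|$ at its right endpoint. Its tilt and reserve are
\[
g':=g+\delta e,\qquad b':=b-1/K,
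\]
and its clock $\tau'$ is the $(g',b')$-clock that agrees with $\tau$ at its left endpoint.

The next lemma shows that the construction is well defined, and that a complete piece saves enough time to pay for a new label.

\begin{lemma}\label{lem:piece}
Consider a moving piece of level $j$ with $\|u\|\le5\nu$, and let $u':=u(g')$.
\begin{enumerate}
\item[(a)] $\|u'\|\le5\nu$.
\item[(b)] Throughout the piece, $\|\Delta h-u'\Delta\tau\|\le2\omega_j$ and $|\tau-\tau'|\le2\delta\omega_j$.
\item[(c)] At the right endpoint, $\tau-\tau'\ge\delta\Theta/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $i$ be the nonzero coordinate of $e$, and let $\lambda$ be the maximum of $\partial_i^2f$ on the segment $[g,g']$. As $\Lambda\delta\le1/2$,
\[
\lambda\le2\Lambda\e\cosh(\Lambda g_i)\le2\Lambda(\e+|u_i|),\qquad\|u'-u\|\le\lambda\delta.
\]
By \eqref{eq:rate}, $\|\Delta h\|\le2\nu\,\Delta\tau$. So if $|u_i|>2\nu$, then $R_i$ and $u_i$ have opposite signs at the right endpoint, and $|g_i'|<|g_i|$. If $|u_i|\le2\nu$, then $|u_i'|\le2\nu+(\e+2\nu)\le5\nu$. This proves (a).

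Since $|u_i|\Delta\tau\le\|R\|+\Delta\ell$, \eqref{eq:delta} yields
\begin{equation}\label{eq:lambda}
\lambda\delta\,\Delta\tau\le2\Lambda\delta\,\big(\e\,\Delta\tau+\Delta\ell+\|R\|\big)\le\Theta\le\omega_j.
\end{equation}
This gives the first bound in (b). Subtracting the equations \eqref{eq:clock} for $\tau$ and $\tau'$, we obtain
\[
\big(1-f(g')-\e b'\big)(\tau-\tau')=\delta\langle e,R\rangle+\frac{\e\,\Delta\tau+\Delta\ell}K-\big[f(g')-f(g)-\delta\langle e,u\rangle\big]\Delta\tau.
\]
The square bracket lies in $[0,\lambda\delta^2/2]$, so by \eqref{eq:lambda} the subtracted term lies in $[0,\delta\Theta/2]$. The sum of the other two terms on the right has absolute value at most $\delta\Theta$, and it equals $\delta\Theta$ at the right endpoint. As the coefficient on the left lies in $[3/4,1]$, the remaining claims follow.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:timetable}]
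Let $s(\sigma)$ be the value at $\sigma$ of the clock of the level-$j_0$ piece containing $\sigma$, and set $s_t:=s(\sigma_t)$. On a piece of level $j+1$ with clock $\tau$, Lemma~\ref{lem:piece}(b) gives
\begin{equation}\label{eq:sync}
|s-\tau|\le\sum_{i\le j}2\delta\omega_i\le3\omega_j.
\end{equation}

\emph{States.} Give each moving piece of level $j$ a phase $a$ such that, at its left endpoint, $h-\tau u'$ is within $\omega_j/2$ of $\omega_j(a+150\Z^q)$. Let $z_t$ consist of $x_t$ and the charts, directions and phases of the pieces containing $\sigma_t$. At most $K$ of these charts are moving, by Lemma~\ref{lem:charts}(c). So the reserve is positive above each moving chart, and the corresponding piece is a moving piece. The tilts of $z_t$ are those of the pieces, and hence $z_t\in Z$.

By Lemma~\ref{lem:piece}(b), \eqref{eq:sync} and $\|u'\|\le1/8$, the distance in \eqref{eq:open} at time $s_t$ is at most $(\frac12+2+\frac38)\omega_j$. Thus $z_t$ is open at $s_t$.

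\emph{Times.} Between endpoints of pieces, $s$ increases as in \eqref{eq:rate}. Consider an endpoint $\sigma\in(0,\Sigma)$, and let $j$ be the highest level at which a piece ends there. Then pieces end there at all levels $\le j$, and the new pieces all start from the current value of the level-$(j+1)$ clock. So the jump of $s$ at $\sigma$ is the sum of the final differences $\tau-\tau'$ of the moving pieces that end there.

By Lemma~\ref{lem:piece}(c), each of these differences is nonnegative, and the jump is at least $\delta\omega_j/2$ if the piece of level $j$ is complete. If it is not complete, then there is a change of level $j$ at $\sigma$, and $s$ gains at least $\delta\omega_j/2$ during the toll.

In particular, $s$ is nondecreasing with $s(0)=0$, and it gains at least $c_t(x_t)$ during the pause that ends at $\sigma_t$, not counting jumps. If the labels of $z_{t-1}$ and $z_t$ differ at level $j$, then a piece of level $j$ ends in $(\sigma_{t-1},\sigma_t]$. The resulting jump or toll adds at least $\delta\omega_j/2$ more to $s_t-s_{t-1}$. This proves \eqref{eq:timetable}.

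Finally, the top clock has the value $(\sigma_T+M)/(1-\e)$ at $\sigma_T$. The bound on $s_T$ follows from \eqref{eq:sigmaT} and \eqref{eq:sync}.
\end{proof}

\section{The lower bound on the line}

The notation of this section is independent of the previous one. Our adversary reads the \emph{distribution} of the algorithm's position. This distribution is determined by the past requests, so the resulting request sequence is a fixed one and the adversary is oblivious.

\subsection{Courses}

We work with points $(s,y)\in\Z^2$. Here $y$ is a position on the line, and the \emph{progress} $s$ is used only for bookkeeping. A function $g$ on a set of such points has \emph{slack} $V\ge0$ if
\[
|g(s,y)-g(s',y')|\le\big(|y-y'|-V|s-s'|\big)_+.
\]
Such a function is a $1$-Lipschitz function of $y$ alone. If $V\ge1$, transporting it by a shear $(s,y)\mapsto(s,y\pm s)$ gives a function with slack $V-1$.

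A \emph{course of type $(r,C,V,\alpha,\gamma)$} is a deterministic procedure of the following form. It starts with the live set $A_0=\{(0,0)\}$, the potential $g_0=0$ and the credit $\Phi_0=0$. In step $t$ it reads an arbitrary nonnegative measure $x$ on $A_{t-1}$, whose total mass we denote by $|x|$. It outputs a finite nonempty set $A_t\subseteq\Z^2$, a function $g_t$ on $A_{t-1}\cup A_t$, and a number $\Phi_t\ge\Phi_{t-1}$. After a bounded number $N$ of steps it halts, with $A_N=\{(r,0)\}$, $g_N(r,0)=0$ and $\Phi_N=Cr$. Every run must satisfy four conditions.
\begin{enumerate}
\item[(C1)] $\langle g_t-g_{t-1},x\rangle\ge(\Phi_t-\Phi_{t-1})\,|x|$ for the measure $x$ read in step $t$.
\item[(C2)] $g_t$ has slack $V$, and $|g_t|\le r/8$.
\item[(C3)] Every $(s,y)\in A_t$ has $0\le s\le r$, \ $|y|\le s/2$, and $|\Phi_t-Cs|\le r\sqrt C/2$.
\item[(C4)] For every $v\in\R$ there are points $(s_t,y_t)\in A_t$ with
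\[
\sum_{t=1}^N\big|y_t-y_{t-1}+v(s_t-s_{t-1})\big|\le r\big(\alpha+\sqrt{v^2+\gamma}\big).
\]
\end{enumerate}
The first two conditions will force online cost $Cr$. The third keeps competing copies of a course apart, and the fourth bounds the offline cost under every shear. A course starts and ends at a single point of potential zero, so translated runs can be concatenated.

We use two operations. The first raises the rate $C$ and consumes one unit of slack. The second restores the slack.

\begin{lemma}[Race]\label{lem:race}
If there is a course of type $(r,C,V,\alpha,\gamma)$ with $1\le V\le\sqrt C/3$, then there is one of type $(6r,\ C+\sqrt C/48,\ V-1,\ \alpha,\ \gamma+1/3)$.
\end{lemma}

We prove this in Section~\ref{sec:race}.

\begin{lemma}[Reset]\label{lem:reset}
If there is a course of type $(r,C,V,\alpha,\gamma)$, then for every $V'\ge0$ there is one of type $(\lceil2\sqrt C\rceil r,\ C,\ V',\ \alpha+\sqrt\gamma,\ 0)$.
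\end{lemma}

\begin{proof}
Define a block as follows. First step from $(0,0)$ to $(r,0)$, with zero potential and no credit. Then run the given course, displaying each point $(s,y)$ at $(r,y)$. The mass on a displayed point is passed to any one of its live preimages. The new course consists of $m:=\lceil2\sqrt C\rceil$ consecutive blocks.

Condition (C1) is inherited. After the first step of a block the progress is constant, so the potentials have slack $V'$. For (C3), note that $|y|\le r/2\le s/2$ and $|\Phi_t-Cs|\le Cr\le mr\sqrt C/2$ for $t\ge1$. In (C4), each block costs at most $r|v|+r(\alpha+\sqrt\gamma)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
There is a course of type $(12,9,1,9,0)$ in which a single point is live. It repeats the following six times. First it increases $s$ by $2$, with zero potential and no credit. Then it makes $18$ steps that alternate between $y=1$ and $y=0$. Each of these earns one unit of credit, and has $g_t=1$ at the old point and $g_t=0$ at the new one.

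Suppose we have a course of type $(r_i,C_i,k_i,\alpha_i,0)$ with $k_i=\lfloor\sqrt{C_i}/3\rfloor\ge1$. Apply Lemma~\ref{lem:race} $k_i$ times, and then Lemma~\ref{lem:reset}. This gives a course of the same form, with
\[
\big(1+\tfrac1{288}\big)C_i\le C_{i+1}\le2C_i,\qquad
\alpha_{i+1}\le\alpha_i+C_i^{1/4},\qquad
\log r_{i+1}\le\log r_i+O(\sqrt{C_i}).
\]
Summing geometric series, $\alpha_i\le O(C_i^{1/4})$ and $\log r_i\le O(\sqrt{C_i})$. Given a large $n$, take the last $i$ with $r_i<n$. Then $C_i\ge\Omega((\log n)^2)$, and by (C3) the positions used by the course lie among $n$ consecutive integers.

Run this course against a set chasing algorithm that starts at $0$. In step $t$, request the positions of the points of $A_t$. Let $x_t$ be the distribution of the algorithm after this request, lifted to $A_t$, and feed it to the next step. Since $g_t$ is a $1$-Lipschitz function of the position, the expected online cost is at least
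\[
\sum_{t=1}^N\big(\langle g_t,x_{t-1}\rangle-\langle g_t,x_t\rangle\big)
=\sum_{t=1}^N\langle g_t-g_{t-1},x_{t-1}\rangle\ge C_ir_i.
\]
By (C4) with $v=0$, the offline cost is at most $\alpha_ir_i$. The run ends at position $0$, so it can be repeated to overcome any additive constant. The competitive ratio is therefore at least
\[
C_i/\alpha_i\ge\Omega(C_i^{3/4})\ge\Omega((\log n)^{3/2}).
\]

For MTS, replace a requested set by the cost function that equals $0$ on the set and $2n$ elsewhere. Any MTS algorithm then yields a set chasing algorithm of no greater cost: replace each state outside the requested set by a point inside it.
\end{proof}

\subsection{The race}\label{sec:race}

It remains to prove Lemma~\ref{lem:race}. Put
\[
T:=Cr,\qquad w:=r/4,\qquad G:=\sqrt{wT}=r\sqrt C/2,\qquad C':=C+\sqrt C/48,
\]
so that $6rC'=6T+G/4$. The new course has six legs, each built from runs of the given course.
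\begin{itemize}
\item Legs 1--3 are consecutive runs.
\item Leg 4 is a single run displayed twice, at $(3r+s,\,y+s)$ and $(3r+s,\,y-s)$. Both images carry the potential of the run, and the run reads the sum of their masses.
\item Leg 5 is a race between two separate runs, named $+$ and $-$ and displayed at $(4r+s,\,y\pm r)$. One of them is discarded, and the survivor $\theta\in\{+1,-1\}$ continues to its end.
\item Leg 6 is a run displayed at $(5r+s,\,y+\theta(r-s))$.
\end{itemize}
We accumulate a \emph{raw credit} $\Phi'$. Outside the race, it grows exactly as the credit of the current run. The credit of the new course is $\min\{\Phi',6rC'\}$, whose increments are at most those of $\Phi'$.

Outside the race, (C1) and (C2) are inherited, except that we must compare the two images in leg 4. Since $|y|\le s/2$, these images meet only at their starting point, and
\[
(y+s)-(y'-s')\ge|y|+|y'|\ge|y-y'|.
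\]
So the potential is well defined on their union, and it has slack $V-1$ there.

\subsubsection{The rule}

Let $\Phi^+,\Phi^-$ be the credits of the two runs. As long as the race lasts we will have $|\Phi^+-\Phi^-|<G$, so the weights
\[
p^\pm:=\frac12-\frac{\Phi^\pm-\Phi^\mp}{2G}
\]
are positive and sum to $1$. Given a measure $x$, choose a side $\sigma\in\{+,-\}$ whose mass $x^\sigma$ is at least $p^\sigma|x|$. Advance that run by one step, on its part of $x$, and let $\phi$ be the credit it earns.

The run \emph{loses} if $\phi\ge2Gp^\sigma$ or if it has now halted. In that case the new live set consists of the other side only, the race is over, and we put $p':=0$. Otherwise let $p':=p^\sigma-\phi/(2G)$, which is the new weight of $\sigma$. In both cases, output
\[
g_t:=\hat g_t+w(\one_\sigma-p').
\]
Here $\one_\sigma$ is the indicator of side $\sigma$, and $\hat g_t$ equals, on each side, the latest potential of that side's run.

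Before the step, the term added to $\hat g_{t-1}$ was $0$ or $\pm w(\one_\sigma-p^\sigma)$, because $\one_{-\sigma}-p^{-\sigma}=-(\one_\sigma-p^\sigma)$. By the choice of $\sigma$, its integral against $x$ was at most $w(x^\sigma-p^\sigma|x|)$. Together with (C1) for the run, this gives
\begin{equation}\label{eq:earn}
\langle g_t-g_{t-1},x\rangle\ge\phi\,x^\sigma+w(p^\sigma-p')|x|\ge\big(p^\sigma\phi+w(p^\sigma-p')\big)|x|.
\end{equation}

During the race, the raw credit earned in leg 5 is defined to be $F(\Phi^+,\Phi^-)$, where
\[
F(a,b):=\Big(1+\frac wG\Big)\frac{a+b}2-\frac{(a-b)^2}{4G}.
\]
For this purpose, the increment $\phi$ is replaced by $\phi':=\min\{\phi,2Gp^\sigma\}$, which matters only in the losing step. In every step $\phi'/(2G)\le p^\sigma-p'$, and $F$ increases by
\[
\int_0^{\phi'}\Big(p^\sigma-\frac\xi{2G}+\frac w{2G}\Big)\,d\xi\ \in\ \big[0,\ p^\sigma\phi+w(p^\sigma-p')\big].
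\]
By \eqref{eq:earn}, (C1) holds during the race. After the losing step, the potential on the surviving side is that of its own run, so the survivor can simply continue.

\subsubsection{The remaining conditions}

\paragraph{Total credit.}
For $0\le b\le a\le T$ with $a-b\le G$,
\begin{equation}\label{eq:bonus}
F(a,b)-b=\Big[\frac{a-b}2-\frac{(a-b)^2}{4G}\Big]+\frac wG\cdot\frac{a+b}2.
\end{equation}
The first term lies in $[0,G/4]$ and the second in $[0,G]$. At the end of the race, let $a$ be the loser's credit, computed with $\phi'$, and let $b$ be the survivor's credit. Either $a=b+G$, and the first term equals $G/4$; or $a=T$, and the second term is at least $G/2$. So leg 5 earns raw credit between $T+G/4$ and $T+5G/4$. Hence the new course ends with credit exactly $6rC'$.

\paragraph{Condition (C2).}
During the race, $|g_t|\le r/8+w\le6r/8$. Pairs of points on the same side inherit the slack. For points of $A_{t-1}\cup A_t$ on opposite sides, the potentials differ by at most $w+2\cdot r/8=r/2$, and the positions differ by at least $r$.

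Two such points were live simultaneously, just before or just after the step, at a moment when $|\Phi^+-\Phi^-|<G$. By (C3) for the two runs, their progress differs by at most $3G/C$. As $V\le\sqrt C/3$, we get $V|s-s'|\le r/2$. Thus $g_t$ has slack $V$.

\paragraph{Condition (C3).}
The bound $|y|\le s/2$ is inherited in legs 1--3. In legs 4--6, we have $|y|\le3r/2\le s/2$.

Consider a live point $(s,y)$ in leg $i$, and let $\hat\Phi$ be the credit of its run. By \eqref{eq:bonus}, $\Phi'$ is within $5G/4$ of $(i-1)T+\hat\Phi$. By (C3) for the run, the latter is within $G$ of $Cs$, which in turn is within $G/4$ of $C's$. Therefore
\[
|\Phi'-C's|\le5G/2\le6r\sqrt{C'}/2.
\]
Truncating $\Phi'$ at $6rC'\ge C's$ preserves this bound.

\paragraph{Condition (C4).}
The offline path follows the image with sign $\theta$ in leg 4, and the survivor in leg 5. It stays put whenever the other run advances. Apply (C4) for the given course with slope $v+\theta$ in leg 4, slope $v-\theta$ in leg 6, and slope $v$ in the other four legs. The total is at most
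\[
r\Big(6\alpha+4\sqrt{v^2+\gamma}+\sqrt{(v+1)^2+\gamma}+\sqrt{(v-1)^2+\gamma}\Big)
\le6r\Big(\alpha+\sqrt{v^2+\gamma+\tfrac13}\Big),
\]
by concavity of the square root. This proves Lemma~\ref{lem:race}.\qed

\end{document}
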